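# Virtual specialness of free-by-cyclic groups, amalgams and relatively cubulated groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a free-by-cyclic group is virtually special if and only if all its cyclic subgroups are virtual retracts. The proof rests on two combination theorems. The first is a relative version of Agol's theorem: a group acting relatively geometrically on a CAT(0) cube complex is virtually special whenever its peripheral subgroups are. The second treats graphs of groups with virtually abelian edge groups. It shows that virtual specialness is preserved by amalgamation over virtually cyclic subgroups, answering a question of Merladet Urigüen and Minasyan.

## 1. Introduction

A group is *virtually special* if it is finitely generated and has a finite-index subgroup that embeds in a finitely generated right-angled Artin group (RAAG). It has *(VRC)* if every cyclic subgroup is a retract of a finite-index subgroup. Virtually special groups are linear over $\mathbb Z$ and virtually RFRS [Ag08], and finitely generated virtually RFRS groups have (VRC) [MM1]. Our main theorem reverses the last two implications for free-by-cyclic groups.

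**Theorem A.** *Let $G=F\rtimes_\phi\mathbb Z$, with $F$ free of finite rank. The following are equivalent.*

1. *$G$ is virtually special.*
2. *$G$ is virtually RFRS.*
3. *$G$ has (VRC).*
4. *Every subgroup of $G$ that is the mapping torus of a linearly growing automorphism of a finite-rank free group has (VRC).*

*In particular, $G$ is virtually special if it does not contain $F_2\times\mathbb Z$.*

Virtual specialness was known when $G$ is hyperbolic [HaW, Ag13, DKM] and when $\phi$ is induced by a surface homeomorphism [Wi21, Liu, PW]. The equivalence of (1) and (3) was known for tubular groups [MM1]. Gersten's group [Ge] is free-by-cyclic and fails (VRC) [WY]. Theorem A says that this failure is the only obstruction.

A relatively hyperbolic pair $(G,\mathcal P)$ acts *relatively geometrically* on a CAT(0) cube complex if the action is cocompact, the peripheral subgroups are elliptic, and every infinite cell stabilizer has finite index in a conjugate of a peripheral subgroup [EG20].

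**Theorem B.** *Let $G$ be hyperbolic relative to virtually special subgroups $P_1,\dots,P_n$. Then $G$ is virtually special in each of the following cases.*

*(a) $G$ acts relatively geometrically on a CAT(0) cube complex.*

*(b) The $P_i$ are one-ended, and for every finite subset of $G\setminus\{1\}$ there are finite-index subgroups $Q_i\lhd P_i$ avoiding it such that $G/\langle\!\langle Q_1,\dots,Q_n\rangle\!\rangle$ is virtually compact special.*

The earlier relative versions of Agol's theorem [GM22, Re] require a proper cocompact cubulation of $G$. For relatively geometric actions, residual finiteness and separability results were known [EG22]. By the relative cubulation theorem of [EN], Theorem B implies that $C'(1/6)$ quotients, with finitely many relators, of free products of finitely many virtually special groups are virtually special.

For a finitely generated group $H$, let
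$$V(H)=\varinjlim \operatorname{Hom}(H',\mathbb Q),$$
where $H'$ runs over the finite-index subgroups. Its elements are *virtual characters*. Call $H\le G$ *visible* if $G$ induces the full profinite topology on $H$ and the restriction $V(G)\to V(H)$ is onto. Virtual retracts are visible.

**Theorem C.** *Let $G$ be the fundamental group of a finite graph of virtually special groups with finitely generated virtually abelian edge groups. If every vertex group is visible, then $G$ is virtually special.*

**Corollary D.** *An amalgam of two virtually special groups over a virtually cyclic subgroup is virtually special. A finite graph of finitely generated virtually abelian groups has virtually special fundamental group if and only if that group has (VRC).*

The first statement answers [MM2, Question 13.5]; that paper proves the corresponding statement for (VRC). We also answer its Questions 13.6 and 13.7.

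**Theorem E.** *Let $G$ be the fundamental group of a finite tree of virtually fibered groups. Suppose each edge group is infinite, virtually cyclic, and a virtual retract of both adjacent vertex groups. Then $G$ virtually fibers.*

The idea common to Theorems B and C is to replace each generator of a RAAG by a commutator. This removes the homological obstructions to extending a homomorphism from a subgroup to a finite-index subgroup of the whole group.

## 2. Tools

A *standard* subgroup of a RAAG $A$ is one generated by a set of vertices. A *parabolic* subgroup is a conjugate of a standard one. An element is *pure* if it is not a proper power and is conjugate to a cyclically reduced word whose support is nonempty and not a join. A subgroup of a cubulated group is *convex-cocompact* if it acts cocompactly on a convex subcomplex.

**(F1)** Every abelian subgroup of $A$ is conjugate into a subgroup $M=\langle p_1\rangle\times\dots\times\langle p_k\rangle$, where the $p_i$ are cyclically reduced pure elements with disjoint, pairwise joined supports. The resulting factorization of an element into powers of pure elements is unique [Se]. The subgroup $M$ is convex-cocompact [Fi]. No nontrivial element of $A$ is conjugate to its inverse.

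**(F2)** Intersections of parabolic subgroups are parabolic, and descending chains of them stabilize. The normalizer of a parabolic $Z$ is $Z\times Z^\perp$, where $Z^\perp$ is the parabolic subgroup given by the link [AM15].

**(F3)** In a group with (VRC), finitely generated virtually abelian subgroups are virtual retracts [Mi].

For the next two facts, let $H$ act freely and cocompactly on a CAT(0) cube complex $C$, with virtually special quotient. The last condition is automatic when $H$ is hyperbolic [Ag13]. We take "special" to include two-sidedness and the absence of all self-osculation.

**(F4)** Convex-cocompact subgroups, and products of two of them, are separable [HW08, Re]. If $H$ is hyperbolic, each quasiconvex subgroup acts cocompactly on a convex subcomplex containing any given compact set [SW].

**(F5)** Let $Y_1,\dots,Y_n$ be convex subcomplexes with a common vertex, and let $K_i\le H$ act cocompactly on $Y_i$. There is a finite-index $H'\le H$ such that each $(K_i\cap H')\backslash Y_i$ embeds in $H'\backslash C$, and all intersections of these embedded subcomplexes are connected [HW12, Theorem 4.25; Sh].

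Lifting a path to the base vertex gives the form of (F5) that we use: *every $x\in H'\backslash C$ has a lift lying in each $Y_i$ whose image contains $x$.*

Let $A^+$ be the RAAG obtained by replacing each vertex $p$ by two non-adjacent vertices $p',p''$. The normal form for graph products shows that
$$\iota\colon A\to A^+,\qquad p\mapsto[p',p''],$$
is injective.

The following criterion extends the Haglund–Wise embedding to actions with stabilizers.

**Lemma 2.1.** *Let $G$ act on a CAT(0) cube complex $C$ with finitely many orbits of hyperplanes. Assume no element swaps the sides of a hyperplane or moves it to one crossing it. Let $\rho\colon G\to A$ be a homomorphism to a RAAG, injective on vertex stabilizers.*

*Suppose each hyperplane $W$ is assigned a left coset $u(W)$ of a standard subgroup, with $u(gW)=\rho(g)u(W)$. Suppose that distinct hyperplanes $W,W'$ dual to edges with a common vertex cross if and only if*
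$$u(W)\cap u(W')\ne\emptyset\quad\text{and}\quad\text{some translate of }W'\text{ equals or crosses }W.$$
*Then $G$ embeds in a RAAG.*

*Proof.* Form $A^*$ from $A$ by adding a generator $x_w$ for each orbit $w$ of hyperplanes. Let $x_w$ commute with the standard subgroup $A_w$ belonging to $w$, and with $x_{w'}$ whenever $w,w'$ contain crossing hyperplanes.

Comparing presentations shows that $A^*=R\rtimes A$. Here $R$ is the possibly infinitely generated RAAG on the pairs $(w,aA_w)$, in which two pairs are adjacent when their orbits contain crossing hyperplanes and their cosets meet.

Co-orient the hyperplanes equivariantly, and label the edges dual to $W$ by $(GW,u(W))$. By hypothesis this defines a local isometry from $C$ to the Salvetti complex of $R$. So the label $l(x,y)\in R$ of a path from $x$ to $y$ is trivial only if $x=y$.

Fix a vertex $o$. The map $g\mapsto l(o,go)\rho(g)$ is a homomorphism to $A^*$. Its kernel fixes $o$ and lies in $\ker\rho$, so it is trivial. ∎

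## 3. Periodic walls in hyperbolic cube complexes

**Lemma 3.1.** *Given $\delta$ and $r>q$, there are $R_0,q'$ with the following property. Let $Z$ be a set of vertices in a $\delta$-hyperbolic graph. Suppose any two points of $Z$ at distance at most $R_0$ are joined by a geodesic in $N_q(Z)$. Then every component of $N_r(Z)$ is $q'$-quasiconvex.*

*Proof.* Points of $N_r(Z)$ at distance $d\le R_0-2r$ are joined inside $N_r(Z)$ by a path of length at most $d+4r$. So shortest paths in $N_r(Z)$ are $(R_0-2r)$-local $(1,4r)$-quasigeodesics. Apply the local-to-global principle and the Morse lemma. ∎

The next lemma builds walls from pieces of hyperplanes, in the spirit of [FiH]. Write $\widehat C=C\cup\partial C$.

**Lemma 3.2.** *Let a hyperbolic group $H$ act freely and cocompactly on a CAT(0) cube complex $C$. Let $Z_0,Z_1\subset\widehat C$ be disjoint closed sets. There are a quasiconvex $K\le H$ and a continuous $h\colon C\to\mathbb R$ such that $h=i$ on $Z_i\cap C$, and $h\bmod\mathbb Z$ is $K$-invariant with $K$-cocompact support.*

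*Proof.* **Half-spaces.** A combinatorial geodesic ray to $\xi\in\partial C$ enters infinitely many half-spaces. They are convex and leave every ball, so their closures shrink to $\xi$. Only finitely many hyperplanes accumulate at $\xi$, since any finite collection of such hyperplanes meets a common ball of uniformly bounded radius. Hence $\xi$ has arbitrarily small neighbourhoods that are closures of half-spaces.

Choose distinct half-spaces $U_1,\dots,U_k$ that miss a common vertex, have closures disjoint from $Z_0$, and together contain all points of $C$ near $Z_1\cap\partial C$. If $k=0$, go to the last step with $h_0=0$ and $K=1$.

Put $\eta_0=\sum_i1_{U_i}$ on vertices. For an integer-valued function $\eta$, let $L_j(\eta)$ be the set of vertices of value $j$ adjacent to a vertex of value $j+1$. Each $L_j(\eta_0)$ is a finite union of convex sets, so all of them are $q$-quasiconvex for some $q$. The set $L_0(\eta_0)$ does not accumulate on $Z_0\cup Z_1$. Fix $o\in L_0(\eta_0)$, and take $R_0,q'$ from Lemma 3.1 with $r=q+2$.

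**Making the wall periodic.** Let $R$ be large. Apply (F5) to the stabilizers of the $U_i$, acting on cocompact convex subcomplexes that contain the $R$-neighbourhoods of their bounding hyperplanes. This gives $H'\le H$.

Let $\eta$ vanish at $o$ and increase by one on entering any $H'$-translate of any $U_i$. By (F5), on every $R$-ball we have
$$\eta=\eta_0\circ g^{-1}+\text{constant}$$
for some $g\in H'$. Moreover $\eta=\eta_0$ on $B(o,R)$.

Lemma 3.1 therefore applies to $L_0(\eta)$. Let $Y$ be the component of its $r$-neighbourhood containing $o$. It is $q'$-quasiconvex, with $q'$ independent of $R$, and contains $L_0(\eta_0)\cap B(o,R/3)$.

The edges of $Y$ on which $\eta$ passes from $0$ to $1$ form a cocycle. Let $h_0$ be its primitive with $h_0(o)=0$, extended multilinearly over cubes. On the vertices of $B(o,R/3)$ it equals $\min(\eta_0,1)$.

Elements of $H'$ change $\eta$ by constants. So the subgroup preserving $\eta$ has finitely many orbits on $L_0(\eta)$. The stabilizer $K$ of $Y$ in this subgroup acts cocompactly on $Y$, and is therefore quasiconvex. It preserves $h_0\bmod\mathbb Z$, whose support is $K$-cocompact.

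**Values at infinity.** Rays $\gamma$ from $o$ to points $\xi\in Z_i\cap\partial C$ diverge uniformly from $L_0(\eta_0)$. For large $R$, the point $\gamma(R/4)$ is therefore much farther than $q'$ from $Y$. By quasiconvexity, $\gamma$ does not meet $Y$ again, and $Y$ does not accumulate at $\xi$. Thus $h_0=i$ near $\xi$. It follows that $h_0=i$ on $Z_i\cap C$ outside a compact set, and that the limit set of $K$ misses $Z_0\cup Z_1$.

**Compact correction.** By Tietze's theorem, there is a compactly supported continuous $f$ with $h_0+f=i$ on $Z_i\cap C$. Only finitely many $K$-translates of its support meet $Z_0\cup Z_1$. By residual finiteness, replace $K$ by a finite-index subgroup containing none of the corresponding nontrivial elements. Take $h=h_0+\sum_{g\in K}f\circ g^{-1}$. ∎

## 4. Proof of Theorem B(a)

Let $G$ act relatively geometrically on $C$. We may assume that the $P_i$ are infinite proper subgroups. After subdividing, we may also assume that cube stabilizers fix their cubes pointwise.

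Choose finite-index $Q_i\lhd P_i$ that embed in RAAGs and lie in every infinite cell stabilizer contained in $P_i$. Let $N$ be their normal closure. If the $Q_i$ avoid a sufficiently large finite set, then:

- $G/N$ is hyperbolic, $N\cap P_i=Q_i$, and $N$ meets finite cell stabilizers trivially [Os, GM08];
- $\bar C=N\backslash C$ is a CAT(0) cube complex [GM23, Corollary 6.6; EG20].

The action of $G/N$ on $\bar C$ is proper and cocompact. By Agol's theorem, there is a finite-index $G_1\lhd G$ containing $N$ such that $G_1/N$ acts freely with special quotient. The nontrivial point stabilizers of $G_1$ on $C$ are the conjugates of the $Q_i$.

Let $Q\lhd P$ be such a conjugate, and let $B$ be its fixed subcomplex. If $gB$ meets $B$, then $g$ normalizes $Q$, so $g\in P$. Hence the finite group $P/Q$ acts cocompactly on $B$. So $B$ is compact, and it embeds in $G_1\backslash C$.

Its image $\bar B\subset\bar C$ is locally convex, hence convex. Indeed, a cube spanned by edges of $\bar B$ at a vertex lifts to a cube spanned by edges of $B$.

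A *corner* of $B$ is a pair of edges $e,e'$ at a vertex $v\in B$, neither contained in $B$, which are equal or span a square. Corners exist because $G\ne P$.

**Proposition 4.1.** *Let $W,W'$ be the hyperplanes dual to a corner of $B$. There are a finite-index subgroup $G'$ with $N\le G'\le G_1$, a homomorphism $\rho$ from $G'$ to a RAAG that is injective on $Q$, and a locally constant $\rho$-equivariant function $u$ from $G'(W\cup W')$ to that RAAG.*

*Proof.* Embed $Q$ in a RAAG $A$, with Salvetti complex $S(A)$. Let $U$ be the closed $\frac14$-neighbourhood of $B$ in the CAT(0) metric. Its distinct translates are disjoint. Its image $\bar U=Q\backslash U$ is the $\frac14$-neighbourhood of $\bar B$.

Let $\Sigma$ be the set of points at distance exactly $\frac14$ from $\bar B$. Its preimage $\widetilde\Sigma\subset U$ is a principal $Q$-bundle over $\Sigma$. The induced $A$-bundle is classified by a map $\Sigma\to S(A)$.

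Let $\Omega$ be the complement of the open $\frac14$-neighbourhood of $\bar B$ in $\bar C\cup\partial\bar C$. Since $\bar B$ is convex, geodesics towards $\bar v$ define a retraction $\Omega\to\Sigma$. Composing gives $\theta\colon\Omega\to S(A)$.

The closure $Z$ of $\bar W\cup\bar W'$ lies in $\Omega$. It contracts along geodesics to a point of $\bar W\cap\bar W'$. By Borsuk's homotopy extension theorem, we may homotope $\theta$ so that it sends $Z$ to the base point.

Let $I$ be the vertex set of $A^+$. View $S(A^+)$ as the set of points of $(\mathbb R/\mathbb Z)^I$ whose nonzero coordinates form a clique. The map $\iota$ is realized by sending each circle of $S(A)$ around the boundary of a unit square. Consequently
$$\iota\theta=(a_i\bmod\mathbb Z)_{i\in I}$$
for continuous *real-valued* functions $a_i\colon\Omega\to[0,1]$.

Apply Lemma 3.2, for $G_1/N$, to $a_i^{-1}(0)$ and $a_i^{-1}(1)$. This gives $h_i$ and $K_i$, with $h_i=a_i$ wherever $a_i$ is an integer. Thus $h=(h_i\bmod\mathbb Z)$ maps $\Omega\cap\bar C$ into $S(A^+)$ and sends $Z\cap\bar C$ to the base point. The straight-line homotopy from $h$ to $\iota\theta$ stays in $S(A^+)$.

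By (F4), choose a convex $K_i$-cocompact subcomplex $Y_i$ containing $\bar U$ and a neighbourhood of the support of $h_i\bmod\mathbb Z$. Apply (F5) to the $Y_i$ and the carriers of $\bar W,\bar W'$. We obtain a finite cover $X=G'\backslash C$. Each $h_i\bmod\mathbb Z$ descends to the embedded image of $Y_i$ and extends by zero to $\alpha_i\colon X\to\mathbb R/\mathbb Z$.

For $x\in X$, take the lift $\tilde x\in\bar C$ supplied by (F5). Then each $\alpha_i(x)$ is either $0$ or $h_i(\tilde x)\bmod\mathbb Z$. Hence $\alpha=(\alpha_i)$ has three properties:

- it takes values in $S(A^+)$ outside the open $\frac14$-neighbourhood of the image of $B$;
- it sends the images of $W,W'$ to the base point;
- it agrees with $h$ on the image of $\Sigma$.

Pull back the universal cover of $S(A^+)$. This gives a $G'$-equivariant principal $A^+$-bundle over the complement of the open $\frac14$-neighbourhood of $G'B$. Over $\widetilde\Sigma$ it is equivariantly isomorphic to $\widetilde\Sigma\times A^+$, with $Q$ acting diagonally through $\iota$. Glue in $U\times A^+$ and its translates to obtain an equivariant bundle over $C$.

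Since $C$ is simply connected, the trivialization over $U$ extends globally. The action then has the form $g(x,a)=(gx,\rho(g)a)$, where $\rho$ is a homomorphism with $\rho|_Q=\iota$. A lift of the base point of $S(A^+)$ gives an invariant section over $G'(W\cup W')$. Its second coordinate is $u$. ∎

There are finitely many $G$-orbits of corners. Apply the proposition to representatives, and choose a finite-index $G_2\lhd G$ containing $N$ and lying in all the resulting subgroups. By conjugation, we obtain a pair $(\rho_j,u_j)$, defined for $G_2$, for each of the finitely many $G_2$-orbits of corners.

Put $\rho=\prod_j\rho_j$. It is injective on vertex stabilizers. Let $u(W)$ be the set of tuples whose $j$-th coordinate is $u_j(W)$ whenever that is defined. This is a coset of a standard subgroup, and crossing hyperplanes have intersecting cosets.

Conversely, let distinct hyperplanes $W,W'$ be dual to edges $e,f$ at $v$. Suppose a $G_2$-translate of $W'$ equals or crosses $W$. Since $G_2\backslash C$ is special, $f=qe'$, where $q\in(G_2)_v$ and $e'$ equals or spans a square with $e$.

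If $q$ fixes $e$ or $e'$, then $W,W'$ cross. Otherwise $(e,e')$ is a corner, and for its index $j$,
$$u_j(W')=\rho_j(q)u_j(W)\ne u_j(W).$$
So Lemma 2.1 embeds $G_2$ in a RAAG. ∎

## 5. Proof of Theorem B(b)

We use the boundary criterion [EG20, Theorem 2.6]. It says that a relatively hyperbolic pair with one-ended peripheral subgroups acts relatively geometrically on a CAT(0) cube complex under the following condition. Any distinct points $x,y$ of the Bowditch boundary lie in $H$-distinct components of the complement of the limit set $\Lambda H$, for some full relatively quasiconvex codimension-one subgroup $H$. Here *full* means that $H$ meets every conjugate of a $P_i$ in a finite or finite-index subgroup.

Let $X$ be the cusped graph, and let $\bar X=N\backslash X$ for a filling with kernel $N$. We need the following facts [GM08, AGM09].

- There is $\delta$ such that $X$ and $\bar X$ are $\delta$-hyperbolic for all sufficiently long fillings.
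- If $D$ is large relative to $\delta$, the parts of horoballs at depth at least $D$ are convex. Call them *deep horoballs*.
- For sufficiently long fillings, $X\to\bar X$ is isometric on $10D$-balls centred at depth zero.

Let $\gamma$ be a geodesic from $x$ to $y$, with $\gamma(0)$ at depth zero. Choose $\ell\gg\delta$, then $D\gg\ell$, and then a sufficiently long filling as in (b). On $\bar X$ put
$$\beta(z)=d(z,\bar\gamma(-\ell))-d(z,\bar\gamma(\ell)).$$
Up to bounded error, $\beta/2$ is the nearest-point projection to $\bar\gamma[-\ell,\ell]$. So there is $c=c(\delta)\ge2$ with two properties. On any geodesic, $|\beta|$ exceeds its maximum at the endpoints by at most $c$. On a geodesic staying $c$-far from that segment, $\beta$ varies by at most $c$. In particular, it varies by at most $c$ on each deep horoball.

Collapse each deep horoball of $\bar X$ to a vertex. The group $G/N$ acts properly and cocompactly on the resulting graph. Map its vertex set injectively and equivariantly, for a compact special finite-index subgroup, into that subgroup's CAT(0) cube complex.

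The images of $\{\beta\le-2c\}$ and $\{\beta\ge2c\}$ have disjoint closures. Indeed, they are disjoint discrete sets. Sequences from them with a common limit could be represented at depth at most $D$, where they would have a common limit in $\partial\bar X$. This contradicts the second property of $c$.

Apply Lemma 3.2 to these closures, and reduce $\lfloor h\rfloor$ modulo $2$. We obtain a function on the vertices of $\bar X$, constant on deep horoballs. The set $E$ of edges on which it changes is invariant and cofinite under a quasiconvex subgroup $K$. It lies in $\{|\beta|\le3c\}$ and contains an odd number of edges of $\bar\gamma[-\ell,\ell]$.

Let $\bar Z$ consist of all geodesics between endpoints of edges of $E$, together with the deep horoballs they meet. It is $q$-quasiconvex for some $q=q(\delta)$, and lies in $\{|\beta|\le5c\}$. Its part at any bounded depth is $K$-cofinite.

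Take $r=q+16\delta+1$ and $R_0\ge3c$ in Lemma 3.1. The preimage $Z\subset X$ of $\bar Z$ satisfies that lemma's hypothesis. At depth at most $2D$ this follows from the local isometry, and at greater depth from convexity of deep horoballs. Let $Y$ be the component of $N_r(Z)$ containing the lifts of $E$ on $\gamma[-\ell,\ell]$. It is $q'$-quasiconvex, with $q'$ depending only on $\delta$.

Loops of length at most $16\delta$ normally generate $\pi_1X$. So the lifts of $E$ in $Y$ form a mod-$2$ cocycle, with a primitive $\tilde h$.

On the image of $Y$ we have $|\beta|\le5c+2r$. Since $\ell$ is large, $\gamma(\pm\ell)$ are much farther than $q'$ from $Y$. The rays beyond them miss $Y$, and $x,y\notin\Lambda Y$. Hence $\tilde h$ extends to a locally constant function on $\partial X\setminus\Lambda Y$ with different values at $x$ and $y$.

Let $H$ be the subgroup of the preimage of $K$ preserving $Y$ and $\tilde h$. It acts cofinitely on the part of $Y$ at any bounded depth, so it is relatively quasiconvex. If a parabolic point lies in $\Lambda Y$, then $Y$ contains its deep horoball, and $H$ contains the corresponding conjugate of $Q_i$. Therefore $H$ is full and $\Lambda H=\Lambda Y$.

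The two level sets of $\tilde h$ in the Cayley graph have $H$-finite boundary. They accumulate at $x$ and $y$ respectively, so neither lies near $H$. Thus $H$ has codimension one, and the $H$-invariant function $\tilde h$ shows that $x,y$ lie in $H$-distinct components. The criterion and part (a) finish the proof. ∎

## 6. Virtually abelian edge groups

For $\lambda\in V(H)$ and $g\in H$, write $\lambda(g)=\lambda(g^d)/d$, with $d$ sufficiently divisible.

### Prescribing values on hyperbolic elements

Let a finitely generated group $H$ act cocompactly, without inversions, on a tree $\mathcal T$. Assume all products $H_eH_f$ of edge stabilizers are separable.

Call hyperbolic elements $s_1,\dots,s_n$ *independent* if there is $r\ge2$ with the following property: whenever the axes of $gs_ig^{-1}$ and $s_j$ share $r$ edges, $i=j$ and $gs_ig^{-1}=s_i$. Fix such elements.

**Lemma 6.1.** *For all sufficiently deep finite-index $H'\lhd H$, the axes of conjugates of the $s_i$ map to immersed periodic lines in $\Delta=H'\backslash\mathcal T$. If two trace the same line, they belong to the same $s_i$ and run in the same direction.*

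*Proof.* These axes contain finitely many orbits of oriented segments of length at most $r$. Separability of edge stabilizers prevents folding.

A segment is determined by its first and last edges. The pairs $(e,f)$ and $(e,gf)$ lie in one orbit exactly when $g\in H_eH_f$. So for deep $H'$, segments from different $H$-orbits have different images. Independence gives the conclusion. ∎

The next lemma is a form of Wise's omnipotence [Wi00] that allows commutators.

**Lemma 6.2.** *There is $n_1\ge1$ with the following property. For each $k\ge0$ there are $n_2\ge1$, equal to $n_1$ if $k=0$, a finite-index $H''\lhd H$, and a homomorphism*
$$\psi\colon H''\to F(y,a_1,b_1,\dots,a_k,b_k)$$
*such that, for sufficiently divisible $d$:*

- *$\psi$ kills its elliptic elements and all $H$-conjugates of $s_i^d$ with $i\ne1$;*
- *each $\psi(gs_1^dg^{-1})$ is conjugate to one of*
$$1,\qquad y^{d/n_1},\qquad\Big(y^{-1}\prod_i[a_i,b_i]\Big)^{d/n_2},$$
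*and the second possibility occurs.*

*Proof.* Take $\Delta$ from Lemma 6.1. In its universal cover, fix an oriented edge $e$ on a line $\ell_0$ coming from $s_1$. Let $\ell_0,\dots,\ell_m$ be all lifts through $e$ of our periodic lines. Distinct ones have bounded overlap.

Take two long circles mapping to the immersed loops of $s_1^{n_1}$ and $s_1^{n_2}$. Mark widely separated copies of $e$, at which the circles follow $\ell_0$: one on the first circle, and $4k+1$ on the second. Label them so that the circles spell $y$ and $y^{-1}\prod[a_i,b_i]$. Only the second circle needs to be long in terms of $k$.

Each generator now labels two marked edges, with opposite exponents. For each such pair and each $j\ge1$, take a long arc of $\ell_j$ running forward from $e$ to a translate of $e$ under the stabilizer of $\ell_j$. Identify its first and last edges with the two marked edges.

Fold this graph. Folding occurs only within bounded distance of the marked edges, so the result immerses in $\Delta$. Extend it to a finite cover by Hall's theorem, and keep the component containing the first circle. The labels define $\psi$ on the corresponding subgroup; restrict it to the normal core.

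One of our lines that crosses a marked edge follows some $\ell_j$ there. If $j=0$, it runs around one of the two circles. Otherwise it follows the attached arc to the partner edge, and the two labels cancel. Lemma 6.1 gives the stated values. ∎

Taking $k=0$ and rescaling gives the following.

> **(∗)** There is $\nu\in V(H)$ whose conjugates vanish on elliptic elements and on $s_2,\dots,s_n$, and take only the values $0,\pm1$ on $s_1$, not always $0$.

For a vertex $v$ of a RAAG $A$, let $\mathcal T_v$ be the tree of the HNN splitting with stable letter $v$. Its edge stabilizers are parabolic, so (F4) gives the separability assumption.

**Lemma 6.3.** *Finitely many pure elements that are hyperbolic on $\mathcal T_v$, and pairwise non-conjugate up to inversion, are independent.*

*Proof.* Suppose $p,p'$ are conjugates of these elements or their inverses, and translate in the same direction along a long common segment. For suitable bounded $a,b>0$, the element $z=p^{-a}p'^b$ fixes a long segment of both axes.

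By (F2) and periodicity, a sufficiently long segment has the same pointwise stabilizer as its whole axis. So both axes have the same pointwise stabilizer $Z$, and $z\in Z$. The elements $p,p'$ normalize $Z$. Being pure and hyperbolic, they lie in $Z^\perp$. Hence $z=1$, and $p=p'$ by (F1). Since no nontrivial element is conjugate to its inverse, independence follows. ∎

**Lemma 6.4.** *Let $E,E'$ be abelian subgroups of a virtually special group $H$. Then $EE'$ is separable. If $E\cap E'=1$, then $V(H)\to V(E)\oplus V(E')$ is onto.*

*Proof.* Both assertions pass to subgroups and finite-index overgroups, so assume $H=A$ is a RAAG.

We claim that pure elements that are distinct up to inversion give linearly independent functionals on $V(A)$. Given finitely many, choose $\mathcal T_v$ on which a specified one is hyperbolic. The hyperbolic ones have distinct axes by Lemma 6.3. In Lemma 6.1, we may also arrange that the subtree spanned by these axes immerses in $\Delta$. High powers then map to a free basis of a subgroup of $\pi_1\Delta$, and powers of the elliptic ones map trivially. That subgroup is a virtual retract by Hall's theorem, which proves the claim.

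By (F1), virtual characters therefore distinguish the elements of $A$. This gives the second assertion.

For the first, put $E\le M$ and $E'\le M'$ as in (F1). The claim gives a homomorphism $f$ to a finitely generated virtually abelian group that is injective on the set $M\cup M'$. By (F4), an element of the closure of $EE'$ has the form $mm'$ with $m\in M$, $m'\in M'$. Double cosets in the target are separable, so $f(mm')=f(ee')$ for some $e\in E$, $e'\in E'$. Then $e^{-1}m=e'm'^{-1}$, so $mm'=ee'$. ∎

### Matching on edge groups

By (F1), a homomorphism from a free abelian group of finite rank to a RAAG is conjugate to one of the form
$$x\mapsto\prod_jp_j^{\lambda_j(x)},\qquad\lambda_j\ne0.$$
Its *type* is the multiset of pairs $(p_j,\lambda_j)$. We identify $(p,\lambda)$ with $(p^{-1},-\lambda)$, and consider $p$ up to conjugacy and isomorphism of its support graph. Types add under products of homomorphisms. Equality of types can be checked on a finite-index subgroup.

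Two homomorphisms to $A(\Gamma)$ of the same type differ, after conjugation, by an isomorphism between induced subgraphs of $\Gamma$. By Hrushovski's theorem [Hr], $\Gamma$ is an induced subgraph of a finite graph $\Gamma'$ in which all such isomorphisms extend to automorphisms. Thus:

> **(∗∗)** Homomorphisms to $A(\Gamma)$ of the same type are conjugate in $A(\Gamma')\rtimes\operatorname{Aut}(\Gamma')$.

**Proposition 6.5.** *Given finitely many abelian subgroups $E$ of a RAAG $A$, there are a finite-index $A'\le A$ and homomorphisms $\Psi,\Theta$ from $A'$ to RAAGs with the following properties. The map $\Psi$ is injective, $\Theta$ has abelian image, and they have the same type on every $A'\cap gEg^{-1}$.*

*Proof.* After applying $\iota$, assume the given subgroups lie in $[A,A]$. Their pure factors then also lie in $[A,A]$, because they have disjoint supports. Let $p_1,\dots,p_n$ represent these factors up to conjugacy and inversion.

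Fix $j$, and choose $\mathcal T_v$ on which $p_j$ is hyperbolic. Apply Lemma 6.2 to the hyperbolic $p_i$, with $s_1=p_j$. Since $n_1$ does not depend on $k$, we may choose $k$ so that
$$p_j^{-n_1}=\prod_{i=1}^k[\alpha_i,\beta_i].$$
Define two homomorphisms from the free group to $A$ by
$$\sigma(y)=1,\quad\sigma(a_i)=\alpha_i,\quad\sigma(b_i)=\beta_i,$$
$$\tau(y)=p_j^{n_1},\quad\tau(a_i)=\tau(b_i)=1.$$
They agree on $y^{-1}\prod[a_i,b_i]$.

Let $\Psi_j$ and $\Theta_j$ be the products of the conjugates of $\sigma\psi$ and $\tau\psi$, over coset representatives of the domain of $\psi$. Then $\Theta_j$ has abelian image. Let $d_j\ge1$ count the cosets giving the second possibility in Lemma 6.2.

Each $gEg^{-1}$ has at most one pure factor conjugate to $p_j^{\pm1}$, and $\psi$ kills suitable powers of the others. On this subgroup, the type of $\Theta_j$ is therefore the type of $\Psi_j$ plus $d_j$ copies of the $p_j$-term in the type of the inclusion.

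With $D=\prod d_j$ and exponents denoting repeated direct factors, take
$$\Psi=\mathrm{id}^{D}\times\prod_j\Psi_j^{D/d_j},\qquad\Theta=\prod_j\Theta_j^{D/d_j}.\qquad∎$$

**Lemma 6.6.** *If $E\le A$ is abelian, there are a finite-index $A'\le A$ and a homomorphism from $A'$ to a RAAG under which $E\cap A'$ is the preimage of a parabolic subgroup.*

*Proof.* Take $M\ge E$ as in (F1), acting cocompactly on a convex subcomplex $Y$. There are finitely many $M$-orbits of hyperplanes dual to edges meeting $Y$. By (F4), choose a finite regular special cover in which $Y$ has embedded quotient and no hyperplane crossing $Y$ is identified with one dual to an edge leaving $Y$. Let $A'$ be its group.

Consider the Haglund–Wise embedding of $A'$, based in $Y$. Geodesics map to reduced words. A geodesic starting in $Y$ stays there exactly when all its letters come from hyperplanes crossing $Y$. So $M\cap A'$ is the preimage of a parabolic subgroup.

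By (F3), there are virtual retractions $r_M,r_E$ onto $M,E$. After shrinking $A'$, take the product with $r_M-r_E\colon A'\to M$. The kernel of this map meets $M$ in $E\cap A'$. ∎

**Proof of Theorem C.** Fix a vertex $v$ of the Bass–Serre tree. Apply Proposition 6.5 to a virtual embedding of $G_v$ in a RAAG and the incident edge groups. We obtain $\Psi,\Theta$ on a finite-index subgroup of $G_v$. By visibility, there is a finite-index $G'\lhd G$ such that both are defined on $G'_v$ and $\Theta$ extends to $G'$, with values in the same free abelian group.

In the finite graph of groups for $G'$, use $\Psi$ at $v$ and the extension of $\Theta$ at every other vertex. View them as maps to one RAAG. By (∗∗), the two restrictions to each edge group are conjugate in a fixed finite extension of a RAAG.

Conjugating along a maximal tree and choosing images of the stable letters assembles these maps into a homomorphism, injective on $G'_v$. Now pass to finite index, and take the product over vertex orbits and $G$-conjugates. This gives a finite-index $G''\le G$ and a homomorphism $\varphi$ from $G''$ to a RAAG, injective on every vertex stabilizer.

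Subdivide the edges, and apply Lemma 6.6 to the images of representatives of the edge stabilizers. Pass to a finite-index normal subgroup $H$, and take the product of $\varphi$ with the conjugates of the resulting homomorphisms. We obtain $\rho\colon H\to A$ and, for each representative edge $e$, a parabolic $P_e$ such that
$$H_w\cap\rho^{-1}(P_e)=H_e$$
at both endpoints $w$.

Let $u(e)$ be a coset of a standard subgroup with stabilizer $P_e$, and extend equivariantly. Distinct adjacent edges in one orbit have disjoint cosets. Lemma 2.1 embeds $H$ in a RAAG. ∎

**Proof of Corollary D.** Let $G=G_1*_{G_0}G_2$, where $G_0$ is a virtually cyclic virtual retract of both factors. Suppose $G_i/N_i$ is finitely generated and virtually abelian. By [MM2, Proposition 6.1], $G$ has a homomorphism to a finitely generated virtually abelian group whose kernel meets $G_i$ inside $N_i$. So finitely generated factors are visible.

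Both assertions now follow from (F3) and Theorem C. ∎

## 7. Gluing virtual characters

A group $H$ acts on $V(H)$ by conjugation, with finite orbits. A *weight* on $H$ is a finitely supported invariant measure on $V(H)$ with nonnegative rational masses. Weights restrict to subgroups. For a weight $m$ and $u\in H$, let $m_u$ be the distribution of $\lambda(u)$, and put
$$\|u\|^2=\int\lambda(u)^2\,dm.$$

A connected cover of degree $d$ with a rational cohomology class $\lambda$ *realizes* the weight of mass $d$ spread evenly over the orbit of $\lambda$. Disjoint unions realize sums. A component of the pullback of a loop $u$ is an *elevation*. An elevation of degree $d'$, on which the class has value $a$, contributes $a^2/d'$ to $\|u\|^2$.

The following is a standard matching argument for covers; compare [Wi00, PW].

**Lemma 7.1.** *Let $G$ be the fundamental group of a finite graph of finitely generated groups, inducing the full profinite topology on each vertex group. Weights on the vertex groups that agree on all edge groups are the restrictions of a weight on $G$.*

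*Proof.* Choose a finite-index $G'\lhd G$ so that all virtual characters involved are defined on the groups $G'\cap G_v$. A common multiple of the weights is realized by copies of the corresponding covers of the vertex spaces.

Over each edge space, the restricted weight determines the number of covers with each isomorphism type of cohomology class. These numbers agree on the two sides, so we can glue. The classes extend by Mayer–Vietoris. Finally, divide by the common multiple. ∎

**Proof of Theorem E.** In the amalgams considered in the proof of Corollary D, virtually cyclic virtual retracts of a factor remain virtual retracts [MM2, Corollary 6.3]. By induction, all vertex groups are visible.

Fibering is an open condition [BNS]. So we may choose a fibered virtual character of each $G_v$ whose conjugates are nonzero on all incident edge groups. Take the probability weight spread evenly over its conjugates and their negatives. Fix an infinite-order element of each edge group $G_e$, and let $\mu_{v,e}$ be its distribution on $\mathbb Q^\times$.

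Multiply the virtual character at $v$ by an independent random scalar with distribution $\prod_e\mu_{w(e),e}$. Here the product is multiplicative convolution over all edges, and $w(e)$ is the endpoint of $e$ farther from $v$. (This is analogous to the tensor construction in [MM2, Lemma 5.1].) The resulting weights agree on every edge.

By Lemma 7.1, some finite-index subgroup has a rational character that is nonzero on every edge group and has finitely generated kernel on every vertex group. Its kernel acts cocompactly on the tree, so it is finitely generated. ∎

## 8. Free-by-cyclic groups

Let $\chi\colon G\to\mathbb Z$ be the height homomorphism.

We first note that $G$ induces the full profinite topology on every subgroup $F_0\rtimes\langle t\rangle$ with $F_0\le F$ finitely generated and $\chi(t)\ne0$. Indeed, Hall's theorem gives characteristic finite-index $F'\le F$ with $F'\cap F_0$ arbitrarily deep, and we use $F'\rtimes\langle t^n\rangle$. So Lemma 7.1 applies to all splittings below.

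### Linear growth

The mapping torus $L$ of a unipotent linearly growing automorphism has an acylindrical splitting with edge groups $\mathbb Z^2$ [AM22, DT]. Its vertex groups are $\mathbb Z^2$ or $F_v\times\langle z_v\rangle$, where $F_v\le F$ is nonabelian of finite rank and $\chi(z_v)\ne0$. Vertices of the second kind occur.

**Lemma 8.1.** *If $L$ has (VRC), then it is virtually special.*

*Proof.* By Theorem C and (F3), it suffices to extend any virtual character $\lambda$ of $F_v\times\langle z_v\rangle$. Subtracting a multiple of $\chi$, assume $\lambda(z_v)=0$.

Choose $c_1,\dots,c_k\in F_v$, with no two having conjugate nontrivial powers, so that each incident edge group is commensurable with a conjugate of some $\langle c_i,z_v\rangle$. By (F3), there are $\mu_i\in V(L)$ with $\mu_i(z_v)=0\ne\mu_i(c_i)$.

Call a weight symmetric if it is invariant under negation. Let $m^\lambda$ be a symmetric weight supported on the orbits of $\pm\lambda$. For a symmetric weight $m$ on $L$, let $m'$ be the part of its restriction to $F_v\times\langle z_v\rangle$ that vanishes on $z_v$. By giving large masses to suitable multiples of the $\mu_i$, arrange that
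$$m'_{c_i}\ge m^\lambda_{c_i}\quad\text{on }\mathbb Q\setminus\{0\},\quad\text{for every }i.$$

Apply (∗) to $F_v$ acting on a Cayley tree. It lets us add any symmetric pair of nonzero atoms to the distribution of one $c_i$, while adding only atoms at zero to the others. So we can enlarge $m^\lambda$ to a weight $m''$ vanishing on $z_v$, with $m''_{c_i}=m'_{c_i}$ away from zero. Add mass at the zero character to $m$ or $m''$ to obtain equality at zero too.

Replacing $m'$ by $m''$ at $v$ changes no edge restriction. Lemma 7.1 now extends $\lambda$. ∎

### Polynomial growth

**Proposition 8.2.** *If $\phi$ grows polynomially and $G$ satisfies condition (4) of Theorem A, then $G$ is virtually special.*

*Proof.* After taking a power, represent $\phi$ by a completely split train track map $f\colon\Gamma\to\Gamma$ [FH]. We use the following properties. Vertices are fixed. Each edge satisfies $f(E)=Eu$, with $u$ a possibly trivial loop in lower strata. A nonfixed edge is *linear* if $u$ is a Nielsen path. Periodic Nielsen paths between vertices cross only fixed and linear edges.

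Let $\Gamma_0$ consist of all vertices and all fixed and linear edges. Add the remaining edges $E_1,\dots,E_n$ in filtration order, and let $X_j$ be the mapping torus after $j$ steps. It may be disconnected.

Let $T$ be the set of vertical loops at vertices. The space $X_j$ is obtained from $X_{j-1}$ by attaching an annulus from some $t_j\in T$ to a loop $s_j$. Both loops have height one.

*In $X_{j-1}$, the subgroup $\langle s_j\rangle$ is its own commensurator, and no nontrivial power of $s_j$ is conjugate to a power of an element of $T$.*

To see this, view $s_j=t_j$ as a lift of $f$ fixing the initial vertex of a lift of $E_j$. If either assertion failed, a power would fix a second vertex on the other side of that edge. This would give a periodic Nielsen path crossing $E_j$.

It follows that the splitting of $X_j$ along the $j$-th annulus is acylindrical for $j\ge1$. For components of $X_0$, use the linear-growth splitting, or the trivial splitting if the monodromy is inner.

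Elements of $T$ are elliptic in all these splittings. For $j=0$, this holds because in a component containing a linear edge, every vertex is the base of a nontrivial closed Nielsen path. Its vertical loop therefore lies in a copy of $\mathbb Z^2$.

Homotope each $s_k$, within $X_{k-1}$, into the lowest possible $X_j$. Put
$$S_j=\{s_k:k>j,\ s_k\subset X_j\}.$$
The elements of $S_j$ that first appear at level $j$ are hyperbolic for its splitting. For $j=0$, this follows from self-commensuration. No two elements of $S_j$ have conjugate nontrivial powers in $X_j$, since the earlier one later becomes conjugate to an element of $T$. By acylindricity, the hyperbolic elements of $S_j$ in each component are independent.

A weight on $X_j$ will mean a weight on each component, all of the same mass. We prove the following by induction.

1. The component groups of $X_j$ are virtually special.
2. For $s\in S_j$ there is a virtual character $\nu_s$ whose conjugates vanish on $(T\cup S_j)\setminus\{s\}$, and take only the values $0,\pm1$ on $s$, not always $0$.
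3. Some weight on $X_j$ satisfies $\|s\|<\|t\|$ for all $s\in S_j$ and $t\in T$.

**Step 1: assertion (1), and assertion (3) for elliptic elements.** For $j=0$, use Lemma 8.1; there are no elliptic elements in $S_0$.

Let $j\ge1$, and write $s=s_j$, $t=t_j$. Fix a virtual character $\lambda_0$ on a component of $X_{j-1}$. We construct a weight containing $\lambda_0$ in its support, with $m_s=m_t$, that retains the inequalities in (3) for $S_{j-1}\setminus\{s\}$.

Write the weight from (3), after rescaling, as a list $\lambda_1,\dots,\lambda_d$ on each component. Replace it by the distribution of $\sum_i\xi_i\lambda_i$, where $\xi$ is uniform on the points of $k^{-1}\mathbb Z^d$ in the unit ball. By symmetry this is a weight, and all norms are multiplied by one constant.

Put $b_u=(\sum_i\lambda_i(u)^2)^{1/2}$, so that $b_s<b_t$. The new distribution $m_u$ is symmetric and supported in $[-b_u,b_u]$. As $k\to\infty$, it converges to the dilation by $b_u$ of a fixed symmetric distribution with support $[-1,1]$. Define
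$$\Phi(y)=\int|x-y|\,d(m_t-m_s)(x).$$
For large $k$, uniform convergence gives $\Phi>0$ on $[-b_s,b_s]$. Jensen's inequality gives $\Phi\ge0$ elsewhere.

Multiply all virtual characters by a large scalar. Then add a small mass on the orbits of $\pm\lambda_0$, using zero characters on other components. The added contribution to $\Phi$ is bounded and compactly supported. So $\Phi\ge0$ and the strict norm inequalities persist.

Choose a rational $\epsilon>0$ such that the atoms of $m_s,m_t$ lie in $\epsilon\mathbb Z$. Taking second differences gives the finite sum
$$m_t-m_s=\sum_{y\in\epsilon\mathbb Z}\frac{\Phi(y)}{2\epsilon}\big(\delta_{y+\epsilon}-2\delta_y+\delta_{y-\epsilon}\big).$$

Consider the probability weight given by a uniformly random conjugate of $y\chi\pm\epsilon\nu_s$, with a uniformly random sign, and by $y\chi$ on other components. Its distribution on $s$ is
$$\delta_y+\kappa\big(\delta_{y+\epsilon}-2\delta_y+\delta_{y-\epsilon}\big),\qquad\kappa>0.$$
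On every other element of $T\cup S_{j-1}$ it is $\delta_y$. Adding nonnegative multiples of these weights makes $m_s=m_t$ and preserves the remaining inequalities.

By Lemma 7.1, the weight extends to $X_j$. Since $\lambda_0$ was arbitrary, the vertex groups are visible, and Theorem C gives (1). We also obtain a weight $m^0$ satisfying (3) for the elliptic elements of $S_j$. For $j=0$ take $m^0=0$.

**Auxiliary covers.** By (1) and Lemma 6.4, Lemmas 6.1 and 6.2 apply at level $j$. Consider a component containing hyperbolic elements of $S_j$.

There are arbitrarily deep finite covers $\hat X$ in which every elevation of these elements traverses an embedded cycle of the underlying graph exactly once. To construct one, apply Lemma 6.1, embed each resulting immersed circle in a graph cover by Hall's theorem, and take a common regular graph cover.

For large primes $q$, some homomorphism from the graph's homology to $\mathbb Z/q$ is nonzero on all these cycles. Let $\hat X_q\to\hat X$ be the corresponding cyclic cover. Vertex and edge spaces lift homeomorphically, while each of these elevations has connected preimage.

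**Step 2: assertion (2).** For hyperbolic $s$, use (∗).

For elliptic $s$, take $\hat X$ so that the previous $\nu_s$ is defined on a vertex space. It vanishes on all adjacent edge spaces. Hence there is a class $\omega$ on $\hat X_q$ equal to $\nu_s$ on one lift of that vertex space and zero on all other vertex spaces.

Let $\tau$ generate the deck group, and take $\omega-\tau^*\omega$. It has the required values on elliptic elements. It vanishes on the elevations of hyperbolic elements of $S_j$, since they are $\tau$-invariant. If the component contains no such hyperbolic elements, simply extend $\nu_s$ by zero in any sufficiently deep cover.

**Step 3: assertion (3).** Fix a hyperbolic $s\in S_j$. By acylindricity, two edges $e,e'$ of its axis have stabilizers with trivial intersection. Lemma 6.4 gives a virtual character $\mu$ equal to $\chi$ on the first stabilizer and $-\chi$ on the second. Choose $\hat X$ on which $\mu$ is defined. The two corresponding edge spaces are distinct, because $\chi$ is nonzero on edge groups.

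Start with the disjoint union
$$(\hat X_q,\chi)\ \sqcup\ (\hat X,\mu)\ \sqcup\ (\hat X_q,-\chi).$$
Cut the first two covers along a copy of the edge space of $e$, and reglue crosswise. Do the same with $e'$ in the last two. The classes agree on the cut spaces, so suitable representing cocycles glue as well.

Distributions of elliptic elements are unchanged. Each regluing concatenates elevations of hyperbolic elements of $S_j$ in pairs, adding their degrees and their values. This cannot increase a norm, since
$$\frac{(a_1+a_2)^2}{d_1+d_2}\le\frac{a_1^2}{d_1}+\frac{a_2^2}{d_2}.$$
For $s$, two elevations of degree $qd$, with values $qd$ and $-qd$, are joined through one of fixed degree $d$ and fixed value. So $\|s\|^2$ drops by at least $2q-O(1)$.

Normalize the total mass to one, and use $\chi$ on other components. As $q\to\infty$, the norms of elliptic elements of $T\cup S_j$ tend to $1$. The norms of hyperbolic elements of $S_j$ have upper limit at most $1$, and that of $s$ has upper limit less than $1$.

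Average these weights over all hyperbolic $s\in S_j$. Add a sufficiently small fixed multiple of $m^0$, and then take $q$ large. This proves (3).

Assertion (1) for $j=n$ is the proposition. ∎

### Proof of Theorem A

The implications (1) ⇒ (2) ⇒ (3) were recalled in the introduction, and (VRC) passes to subgroups. Assume (4). By Proposition 8.2, we may suppose that $\phi$ grows exponentially.

The nontrivial maximal polynomially growing subgroups of $F$ form, up to conjugacy, a finite malnormal family of finitely generated subgroups $F_i$ [Le]. After taking a power, each conjugacy class is invariant. Then $G$ is hyperbolic relative to their mapping tori $P_i=F_i\rtimes\mathbb Z$ [Gh, DL]. These are one-ended, and they are virtually special by Proposition 8.2.

Choose deep characteristic finite-index subgroups $F_i'\le F_i$, avoiding a given finite subset of $G\setminus\{1\}$. By the Dehn filling theorem [Os], $\bar F=F/\langle\!\langle F_i'\rangle\!\rangle$ is hyperbolic. The group
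$$G/\langle\!\langle F_i'\rangle\!\rangle=\bar F\rtimes\mathbb Z$$
is hyperbolic relative to the virtually cyclic groups $P_i/F_i'$, so it is hyperbolic too.

A hyperbolic mapping torus of a hyperbolic group is cubulated, by [DKM], which builds on [HaW]. This is our only use of that theorem. So $\bar F\rtimes\mathbb Z$ is virtually compact special [Ag13].

By the malnormal special quotient theorem [Wi21], its fillings along sufficiently deep finite-index normal subgroups of the $P_i/F_i'$ are virtually compact special. Choose these subgroups to avoid the image of the given finite set. The composite fillings satisfy the hypothesis of Theorem B(b), so $G$ is virtually special.

Finally, mapping tori of linearly growing automorphisms contain $F_2\times\mathbb Z$. So (4) holds vacuously if $G$ contains no such subgroup. ∎
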